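\documentclass[a4paper,11pt,fleqn,parskip=half-]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,mathtools,amssymb,amsthm,enumitem}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rsc}{\mathrm{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\nm{\lVert}{\rVert}
\DeclarePairedDelimiter\sk{\langle}{\rangle}
\setlist[enumerate]{label={\normalfont(\arabic*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\title{Classification of ancient Yamabe flows\\ with finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
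\maketitle

\begin{abstract}
We classify the ancient Yamabe flows of finite energy in the conformal class of the round sphere of dimension $m\geq3$. No symmetry and no curvature bound is assumed, and the flow may be given on a non-compact subset such as $\R^m$. As $t\to-\infty$, every such flow decomposes into a finite number $k$ of round spheres. The flows with $k$ spheres form a manifold of dimension $k(m+2)$. It is homeomorphic, equivariantly under the M\"obius group, to the space of $k$-element subsets of $\Hyp^{m+1}$ with real labels. We also determine the law of motion of the spheres.
\end{abstract}

The Yamabe flow $\frac{\partial}{\partial t}g=-\Rsc_g\,g$, introduced by Hamilton \cite{Ham}, moves a Riemannian metric within its conformal class at a speed given by the scalar curvature $\Rsc_g$. Its forward behaviour on closed manifolds is known from the work of Chow \cite{Chow}, Ye \cite{Ye}, Schwetlick and Struwe \cite{SS} and Brendle \cite{Bre}.

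On surfaces the equation is the Ricci flow, and two basic problems are completely solved. Giesen and Topping \cite{GT,Top} settled the initial value problem without curvature assumptions. Daskalopoulos, Hamilton and Sesum \cite{DHS} found all \emph{ancient} flows on $\Sp^2$, that is, all flows defined for $t\in{]-\infty,T[}$: they are the shrinking round spheres and the King--Rosenau solutions. Schulz \cite{Sch1,Sch2,Sch3} asked how much of the first result survives in dimension $m\geq3$ and constructed flows on non-compact manifolds from initial metrics of unbounded curvature. We take up this question for the second result. Besides the round flows, the following ancient flows are known in the conformal class of $(\Sp^m,g_{\Sp^m})$.
\begin{itemize}
\item King \cite{King} found explicit rotationally symmetric flows which resemble a long cylinder for $t\to-\infty$. Daskalopoulos, del Pino, King and Sesum \cite{DPKS} constructed larger families of this kind.
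\item Daskalopoulos, del Pino and Sesum \cite{DPS} constructed rotationally symmetric flows which resemble round spheres joined by thin necks. Along these ``towers of bubbles'', $\abs{t}$ times the curvature is unbounded.
\item Recently, Chen, Kim and Musso \cite{CKM} constructed continuous families of multi-bubble flows without rotational symmetry.
\end{itemize}
These results produce particular families. Our aim is to find \emph{all} ancient flows of \emph{finite energy}, by which we mean $\vol(g(t))\leq C(1+\abs{t})^{m/2}$. On the sphere, this says that the Yamabe quotient stays bounded as $t\to-\infty$, because the quotient equals $-\frac{d}{dt}\vol(g(t))^{2/m}$ and is non-increasing. On $\Sp^2$ the condition holds automatically by the Gauss--Bonnet theorem.

Let $\Hyp=\{a=(a^0,\vec a)\in\R\times\R^{m+1} : a^0=(1+\abs{\vec a}^2)^{1/2}\}$ be hyperbolic space of dimension $m+1$. Its ideal boundary is $\Sp^m$ and its isometry group is the M\"obius group of $\Sp^m$. Let $\mathcal C_k$ be the space of all sets of $k$ distinct points of $\Hyp$ in which each point carries a real number as label. The M\"obius group moves the points and keeps the labels.

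\begin{thm}[Classification]\label{thm:main}
Let $m\geq3$ and let $N\subset\Sp^m$ be empty or a closed submanifold of dimension less than $\frac{m(m-2)}{m+2}$.
\begin{enumerate}
\item Every ancient Yamabe flow of finite energy on $\Sp^m\setminus N$ which is conformal to $g_{\Sp^m}$ extends smoothly to $\Sp^m$. There is an integer $k\geq1$, called the \emph{degree} of the flow, such that
\[\lim_{t\to-\infty}\bigl(m(m-1)\abs t\bigr)^{-\frac m2}\vol(g(t))=k\abs{\Sp^m}.\]
\item For every $k\geq1$, the space $\mathcal M_k$ of these flows on $\Sp^m$ with degree $k$ is homeomorphic to $\mathcal C_k$ by a map which commutes with the M\"obius group. In particular, $\mathcal M_k$ is a connected manifold of dimension $k(m+2)$.
\end{enumerate}
\end{thm}

Here each flow is taken on its maximal time interval, and the topology is that of smooth convergence on compact sets of space-time. To describe the flows, we write
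\begin{align}\label{eqn:variables}
g(t)=m(m-1)\abs t\;v(\cdot,\tau)^{\frac4{m-2}}g_{\Sp^m},\qquad \tau=-\tfrac{m+2}{4}\log\abs t
\end{align}
for $t<0$. The conformal factors of the round metrics of radius one are the \emph{bubbles}
\[U_a(x)=(a^0-\vec a\cdot x)^{-\frac{m-2}{2}},\qquad a\in\Hyp.\]
The mean value of $U_a^{(m+2)/(m-2)}U_{a'}$ over $\Sp^m$ is a function $q$ of $\dist(a,a')$ only.

\begin{thm}[Law of motion]\label{thm:motion}
For every flow of degree $k\geq2$ there are smooth curves $a_1(\tau),\dots,a_k(\tau)$ in $\Hyp$ such that, as $\tau\to-\infty$,
\begin{enumerate}
\item $\nm{v-\sum_iU_{a_i}}_{H^1(\Sp^m)}=O(\abs\tau^{-\frac12-\frac1m})$,
\item $\min_{i\neq j}\dist(a_i,a_j)=\frac{2}{m-2}\log\abs\tau+O(1)$,
\item $\frac{m^2-4}{4(m+1)}\,\frac{da_i}{d\tau}=\sum_{j\neq i}\nabla_{a_i}q(\dist(a_i,a_j))+O(\abs\tau^{-1-\frac2m})$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}
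\item Flows of degree one are round and flows of degree two are rotationally symmetric. An open and dense subset of $\mathcal M_k$ consists of flows without rotational symmetry if $k\geq3$, and of flows without any symmetry if $k\geq m+2$.
\item Given any $k\geq2$ distinct points $x_1,\dots,x_k\in\Sp^m$, there is a flow of degree $k$ whose normalised volume measure converges to $\frac1k\sum_i\delta_{x_i}$ as $t\to-\infty$.
\end{enumerate}
\end{cor}

\begin{rem*}
If $N$ is a point, Theorem~\ref{thm:main} classifies the positive ancient solutions of finite energy of the critical fast diffusion equation on $\R^m$. By equivariance it also classifies the flows on spherical space forms. Flows of infinite energy, such as those in \cite{King,DPKS}, are not covered.

Several ideas in the proof are borrowed. We regard fast diffusion as a gradient flow in $H^{-1}$, following Brezis \cite{Brezis}. Struwe's compactness theorem \cite{Struwe} and the parameters of Bahri and Coron \cite{BC} were applied to the Yamabe flow in \cite{SS,Bre}. Uniqueness rests on a cone condition as in the theory of inertial manifolds \cite{MS}. Existence rests on a topological shooting argument, as for multi-solitons in \cite{CMM}. Ancient gradient flows near a single critical point were parametrised by Choi and Mantoulidis \cite{CM}; here the critical points lie at infinity. The key observation is that the cone condition holds in $H^{-1}$, uniformly near all sums of bubbles, because ancient flows have non-negative scalar curvature. No analysis of the necks is needed.
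\end{rem*}

\section{Energy and pointwise bounds}

Integrals are taken over $\Sp^m$ with respect to the round measure of total mass one. Let
\[p=\frac{m+2}{m-2},\qquad L=1-\frac{4}{m(m-2)}\Delta_{\Sp^m},\qquad \sk{f,h}=\int fLh,\qquad F(v)=L^{-1}(v^p).\]
Let $H=H^1(\Sp^m)$, with norm $\nm f=\sk{f,f}^{1/2}$, and let $\nm\cdot_r$ be the norm of $L^r$. The Sobolev inequality and its dual read $\nm f_{p+1}\leq\nm f$ and $\nm{L^{-1}f}\leq\nm f_{(p+1)/p}$. The M\"obius group acts linearly on conformal factors. This action is unitary on $H$, is isometric on $L^{p+1}$, commutes with $F$ and permutes the bubbles. We have $LU_a=U_a^p$ and $\nm{U_a}=1$.

The scalar curvature of $v^{4/(m-2)}g_{\Sp^m}$ is $m(m-1)v^{-p}Lv$. In the variables \eqref{eqn:variables}, the Yamabe flow therefore becomes
\begin{align}\label{eqn:flow}
\tfrac{\partial}{\partial\tau}v^p=v^p-Lv,\qquad\text{or}\qquad \dot Z=Z-v\quad\text{for }Z=F(v).
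\end{align}
A \emph{solution} is a smooth, positive solution of \eqref{eqn:flow} on $\Sp^m$ times an interval. Translation in $\tau$ corresponds to parabolic rescaling of $g$.

The maximum principle applied to $\frac{\partial}{\partial t}\Rsc=(m-1)\Delta_g\Rsc+\Rsc^2$ shows that the inequality $Lv\geq0$ is preserved, and that $\Rsc\geq-1/(t-t_0)$ for a flow starting at time $t_0$. Hence ancient solutions satisfy $Lv\geq0$. Also $\max v(\tau+s)\leq e^{s/p}\max v(\tau)$ for $s\geq0$. Where $v$ lies between two positive constants, the estimates of Krylov--Safonov and Schauder bound all its derivatives. In particular, a solution can be continued as long as it has a positive lower bound.

We use the two functionals
\[J(f)=\tfrac12\nm f^2-\tfrac1{p+1}\int\abs f^{p+1},\qquad I(v)=\tfrac{p}{p+1}\int v^{p+1}-\tfrac12\nm{F(v)}^2 .\]
Both take the value $\frac1m$ on bubbles.

\begin{lem}[Energy]\label{lem:energy}
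For $0\leq v\in H$ we have $J(F(v))\leq I(v)=J(v)-\frac12\nm{v-F(v)}^2$. Along a solution, $\dot I=-\nm{\dot Z}^2$ and $e^{-\tau}\nm{\dot Z}$ is non-increasing. In particular,
\begin{align}\label{eqn:speed}
\nm{\dot Z(\tau)}^2\leq e^2\bigl(I(v(\tau-1))-I(v(\tau))\bigr).
\end{align}
\end{lem}

\begin{proof}
The inequality follows from Young's inequality applied to $\nm Z^2=\int v^pZ$, and the identity from $\sk{v,Z}=\int v^{p+1}$. Moreover, $\dot I=\sk{v-Z,\dot Z}$ and
\[\tfrac12\tfrac{d}{d\tau}\nm{\dot Z}^2=\nm{\dot Z}^2-p\int v^{p-1}\dot v^2\leq\nm{\dot Z}^2.\qedhere\]
\end{proof}

\begin{lem}[Upper and lower bound]\label{lem:bounds}
There exists $c=c(m)>0$ with the following properties.
\begin{enumerate}
\item If $v$ is smooth and $Lv\geq0$, then $v\geq c\sk{v,U_a}U_a$ for every $a\in\Hyp$.
\item If $v$ is a solution on $[0,\delta]$ with $\delta\leq1$, and if $\int_{\{v(0)>\ell\}}v(0)^{p+1}\leq c\,\delta^{m/2}$ for some $\ell>0$, then $v(\delta)\leq2e\ell$.
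\end{enumerate}
\end{lem}

\begin{proof}
(1) By M\"obius invariance we may assume $U_a=1$. Then $\sk{v,U_a}=\int Lv$, and the Green's function of $L$ has a positive lower bound.

(2) We use De Giorgi's iteration. The function $u=e^{-\tau/p}v$ satisfies $\frac{\partial}{\partial\tau}u^p=-\kappa(\tau)Lu$ with $\kappa\geq e^{-1}$. Let $\ell_j=(2-2^{-j})\ell$, $\tau_j=(1-2^{-j})\delta$ and
\[y_j(\tau)=\int\Bigl(\int_0^{u}pr^{p-1}(r-\ell_j)_+\,dr\Bigr).\]
The inner integral is comparable to $u^{p-1}(u-\ell_j)_+^2$, and $\dot y_j\leq-\kappa\nm{(u-\ell_j)_+}^2$. On $\{u>\ell_j\}$ we have $u\leq2^{j+1}(u-\ell_{j-1})$. By the inequalities of H\"older and Sobolev,
\[y_j\leq C\Bigl(\int_{\{u>\ell_j\}}u^{p+1}\Bigr)^{\frac2m}\nm{(u-\ell_j)_+}^2\leq-C(4^jy_{j-1})^{\frac2m}\,\dot y_j .\]
We integrate over $[\tau_{j-1},\tau_j]$, using $y_j\leq y_{j-1}$, the monotonicity of $y_{j-1}$ and $e^{-x}\leq1/x$. This gives $y_j(\tau_j)\leq C^j\delta^{-1}y_{j-1}(\tau_{j-1})^{1+2/m}$. If $\delta^{-m/2}y_0(0)$ is small, then $y_j(\tau_j)\to0$ and hence $u(\delta)\leq2\ell$.
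\end{proof}

For flows which are smooth across $N$ at the initial time, removability was studied in \cite{Sch3}. The next lemma assumes finite volume instead.

\begin{lem}[Removable singularities]\label{lem:removable}
Let $N$ be as in Theorem~\ref{thm:main}. Let $v>0$ be smooth and satisfy \eqref{eqn:flow} in $(\Sp^m\setminus N)\times[\tau_0,\tau_1]$, with $\nm v_{p+1}$ bounded. Then $v$ extends to a solution on $]\tau_0,\tau_1]$.
\end{lem}

\begin{proof}
Standard cut-off functions which vanish in the $r$-neighbourhood of $N$ converge to $1$ in $W^{2,(p+1)/p}$ as $r\searrow0$, because $m-\dim N>\frac{4m}{m+2}=2\frac{p+1}{p}$. Hence \eqref{eqn:flow} holds on $\Sp^m$ in the sense of distributions. Let $v_j$ be solutions whose initial values converge to $v(\tau_0)$ in $L^{p+1}$, and let $Z_j=F(v_j)$. Then
\[\tfrac12\tfrac{d}{d\tau}\nm{Z-Z_j}^2=\nm{Z-Z_j}^2-\int(v-v_j)(v^p-v_j^p)\leq\nm{Z-Z_j}^2,\]
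as one checks by regularising with $e^{-\varepsilon L}$. So $Z_j\to Z$ in $H$, uniformly on the intervals of existence. In particular, $\int v_j^p=\sk{Z_j,1}$ has a uniform positive lower bound for large $j$.

Suppose that $v_j\leq\ell$ and $Lv_j\geq-\gamma v_j^p$ with $\gamma\geq0$. The Green's function of $L+\gamma\ell^{p-1}$ then gives $v_j\geq c(\ell,\gamma)\int v_j^p$. For fixed $j$, the maximum principle provides such $\ell$ and $\gamma$, so $v_j$ exists up to time $\tau_1$. For $\tau\geq\tau_0+\delta$, Lemma~\ref{lem:bounds} and the bound $\Rsc\geq-1/(t-t_0)$ provide $\ell$ and $\gamma$ independently of $j$. Thus $v_j$ converges smoothly for $\tau>\tau_0$ to a solution, which must be $v$.
\end{proof}

\section{Sums of bubbles}

From now on $k\geq1$ is fixed, and $C,c>0$ denote constants depending only on $m$ and $k$. By M\"obius invariance, $q(d)=\int(\cosh d-x_1\sinh d)^{-(m-2)/2}$. The expression in brackets is at least $\frac12e^d(1-x_1)$, and $(1-x_1)^{-s(m-2)/2}$ is integrable for $s<\frac m{m-2}$. Dominated convergence shows that, as $d\to\infty$,
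\begin{align}\label{eqn:q}
e^{\frac{m-2}2d}q(d)\to q_\infty\in{]0,\infty[},\qquad q'(d)/q(d)\to-\tfrac{m-2}2 .
\end{align}
The same bound gives $\int U_a^{p+1-s}U_{a'}^s\leq C_s\,q(\dist(a,a'))^s$ for $0<s<\frac m{m-2}$. Since $q=\sk{U_a,U_{a'}}$, we also have $q(d)<1$ for $d>0$.

For a \emph{parameter} $\xi=(b,a)\in\R^k\times\Hyp^k$ we write $U_i=U_{a_i}$, $q_{ij}=\sk{U_i,U_j}$ and
\[Q=\sum_{i<j}q_{ij},\qquad \Lambda(\xi)=Q+\abs b^3 .\]
If $\Lambda(\xi)$ is small, the points $a_i$ are far apart. In this case we set
\[\sigma_\xi=\sum_i(1+b_i)U_i,\qquad u_i=(1+b_i)^{\frac1p}U_i,\qquad V_\xi=\sum_iu_i,\qquad A_\xi=p\sum_iU_i^{p-1}.\]
Let $X\geq Y$ be the largest and the second largest of the functions $u_i$ at each point, with $Y=0$ if $k=1$. Then
\begin{align}\label{eqn:XY}
\int X^{p+1-s}Y^s\leq C_sQ^s\quad\text{for }0<s<\tfrac m{m-2},\qquad\nm{X^{p-1}Y}_{\frac{p+1}p}\leq CQ^{\frac p{p+1}},
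\end{align}
where the second bound follows from the first with $s=1$. The map $f\mapsto\abs f^{p-1}$ from $L^{p+1}$ to $L^{m/2}$ is uniformly continuous on bounded sets. Together with \eqref{eqn:XY}, this yields
\begin{align}\label{eqn:weight}
\nm[\big]{p\abs f^{p-1}-A_\xi}_{\frac m2}\to0\qquad\text{as }\Lambda(\xi)+\nm{f-\sigma_\xi}\to0 .
\end{align}
We will combine this with the inequality $\abs{\int Ah_1h_2}\leq\nm A_{m/2}\nm{h_1}\nm{h_2}$.

Let $\psi_{i0}=U_i$ and let $\psi_{i1},\dots,\psi_{i,m+1}$ be the derivatives of $U_a$ at $a=a_i$ in orthonormal directions of $\Hyp$. If $U_i=1$, these derivatives are $\frac{m-2}2x_l$. Hence the functions $\psi_{il}$ with fixed $i$ are orthogonal, and
\begin{align}\label{eqn:psi}
L\psi_{il}=\mu_l\,pU_i^{p-1}\psi_{il},\qquad\abs{\psi_{il}}\leq CU_i .
\end{align}
Here $\mu_0=\frac1p$, and for $l\geq1$ we have $\mu_l=1$ and $\nm{\psi_{il}}^2=c_m\vcentcolon=\frac{m^2-4}{4(m+1)}$. By \eqref{eqn:psi}, $\sk{\psi_{il},\psi_{jl'}}=O(Q)$ for $i\neq j$. Let $E_\xi$ be the span of all $\psi_{il}$, which is the tangent space of $\xi\mapsto\sigma_\xi$. Let $P$ and $P_{il}$ be the orthogonal projections onto $E_\xi$ and $\R\psi_{il}$. We define self-adjoint operators on $H$ by
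\[B=\sum_{i,l}\mu_lP_{il},\qquad Kf=L^{-1}(A_\xi f).\]

\begin{lem}[Spectral gap]\label{lem:gap}
As $\Lambda(\xi)\to0$, we have $B\leq P+o(1)$ and $KB=P+o(1)$ as operators, and
\[\sk{Kw,w}\leq\bigl(\tfrac m{m+4}+o(1)\bigr)\nm w^2\quad\text{for all }w\perp E_\xi.\]
\end{lem}

\begin{proof}
The operator $pL^{-1}$ has the eigenvalues $p$, $1$ and $\frac m{m+4}$ on the spherical harmonics of degree $0$, $1$ and $2$, and all its other eigenvalues are smaller. By M\"obius invariance,
\[L^{-1}(pU_i^{p-1}\,\cdot\,)=\sum_l\mu_l^{-1}P_{il}+K_i\]
with a compact operator $0\leq K_i\leq\frac m{m+4}$ which annihilates each $\psi_{il}$.

M\"obius transformations which leave every compact set converge weakly to zero as operators on $H$. Indeed, they map a smooth function to functions bounded by a multiple of $U_a$, and $\int U_a\to0$. Since $K_i$ and $P_{il}$ are compact, any product of two of them with different indices $i\neq j$ has norm $o(1)$. Therefore $P=\sum P_{il}+o(1)$, which gives the first two claims. Moreover, $K'=\sum K_i$ satisfies $K'^2\leq\frac m{m+4}K'+o(1)$, which gives the third.
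\end{proof}

\begin{lem}[Parameters]\label{lem:parameters}
If $r_0>0$ is small, then the set
\[\cN=\{\sigma_\xi+w:\ \Lambda(\xi)<r_0,\ w\perp E_\xi,\ \nm w<r_0\}\]
is open in $H$. The parameter $\xi$ of $Z\in\cN$ is unique up to permutation, and locally it is a smooth function of $Z$ with differential bounded by $C$. If $\Lambda(\xi')+\nm{Z-\sigma_{\xi'}}$ is sufficiently small, then $Z\in\cN$ and, after a permutation,
\begin{align}\label{eqn:close}
\dist(\xi,\xi')+\nm w\leq C\nm{Z-\sigma_{\xi'}}.
\end{align}
\end{lem}

\begin{proof}
(Compare \cite{BC}.) The differential of $\xi\mapsto\sigma_\xi$ is uniformly injective and the second derivatives are bounded. Hence, if $\Lambda(\xi')+\nm{Z-\sigma_{\xi'}}$ is small, the function $\xi\mapsto\nm{Z-\sigma_\xi}^2$ is uniformly convex on a ball of fixed radius around $\xi'$. It has exactly one critical point in this ball, and that point satisfies \eqref{eqn:close}. Criticality means $Z-\sigma_\xi\perp E_\xi$, and the implicit function theorem gives the dependence on $Z$.

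Suppose now that $\Lambda(\xi)$, $\Lambda(\xi')$ and $\nm{\sigma_\xi-\sigma_{\xi'}}$ are small. Pairing with $U_i$ shows that $\sum_jq(\dist(a_i,a_j'))$ is close to $1$. At most one summand is not small, so $a_i$ is close to one of the points $a_j'$. After a permutation, $\xi$ lies in the ball above. This proves uniqueness.
\end{proof}

\begin{lem}[Attraction]\label{lem:attraction}
If $r_0$ is small enough, the following holds for $\Lambda(\xi)<r_0$ with some $c_0>0$.
\begin{enumerate}
\item $\nm{F(V_\xi)-\sigma_\xi}\leq CQ^{\frac p{p+1}}$ and $I(V_\xi)\leq\frac km-c_0\Lambda(\xi)$.
\item As $\Lambda(\xi)\to0$, we have $J(\sigma_\xi+w)\geq\frac km-o(1)$, uniformly for $w\perp E_\xi$ with $\nm w<r_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first bound follows from $\abs{V_\xi^p-\sum u_i^p}\leq CX^{p-1}Y$ and \eqref{eqn:XY}. Expanding around the largest summand, we also find
\[V_\xi^{p+1}\geq\sum_iu_i^{p+1}+(p+1)\sum_{i\neq j}u_i^pu_j-CXY^p .\]
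By \eqref{eqn:XY} with $s=1+\frac2m<p$, the last term has integral $o(Q)$. With $\beta_i=(1+b_i)^{1/p}$ we obtain
\[I(V_\xi)\leq J(V_\xi)\leq\sum_i\Bigl(\frac{\beta_i^2}2-\frac{\beta_i^{p+1}}{p+1}\Bigr)+\sum_{i<j}\bigl(\beta_i\beta_j-\beta_i^p\beta_j-\beta_i\beta_j^p\bigr)q_{ij}+o(Q).\]
The right hand side is at most $\frac km-c\abs b^2-cQ$.

(2) By \eqref{eqn:weight} and Lemma~\ref{lem:gap}, the function $s\mapsto J(\sigma_\xi+sw)$ is convex on $[0,1]$ if $r_0$ is small. At $s=0$, its value is $\frac km+o(1)$ and its derivative is $\sk{\sigma_\xi-F(\sigma_\xi),w}=o(1)$.
\end{proof}

We fix $r_0$. Struwe's theorem \cite{Struwe} (see also \cite[Chapter 3]{DHR}), combined with the classification of positive solutions in \cite{CGS}, states the following. If $v_j\geq0$ is bounded in $H$ and $\nm{v_j-F(v_j)}\to0$, then there is an integer $l\geq0$ such that, along a subsequence, $v_j$ differs by $o(1)$ in $H$ from a sum of $l$ bubbles whose mutual distances in $\Hyp$ tend to infinity. In particular, $\int v_j^{p+1}\to l$ and $I(v_j)\to\frac lm$ along this subsequence.

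For $\eta>0$ let
\[\cV_\eta=\bigl\{0<v\in C^\infty(\Sp^m):\ Lv\geq0,\ \nm{v-F(v)}<\eta,\ \abs{I(v)-\tfrac km}<\eta\bigr\}.\]

\begin{lem}[Compactness]\label{lem:compact}
Let $\eta$ be sufficiently small.
\begin{enumerate}
\item If $v\in\cV_\eta$, then $F(v)=\sigma_\xi+w\in\cN$, where $\Lambda(\xi)+\nm w=o(1)$ as $\eta\to0$. Moreover, $v\geq cU_i$ for every $i$.
\item Along a solution in $\cV_\eta$ we have $\abs{\dot\xi}\leq C\nm{\dot Z}\leq C\eta$. Solutions in $\cV_\eta$ on $[\tau_1-2,\tau_2]$ whose parameter at one time lies in a given compact set are uniformly bounded away from zero and in every $C^l$-norm on $\Sp^m\times[\tau_1,\tau_2]$.
\end{enumerate}
\end{lem}

\begin{proof}
The identity $\frac1m\nm v^2=J(v)-\frac1{p+1}\sk{v-F(v),v}$ shows that $\cV_\eta$ is bounded in $H$. So (1) follows from Struwe's theorem and Lemmata \ref{lem:parameters} and \ref{lem:bounds}\,(1).

In (2), the bound on $\dot\xi$ follows from Lemma~\ref{lem:parameters}. The parameters therefore stay in a compact set, and (1) gives a lower bound for $v$. For $\ell=2\max\sigma_\xi$ we have $\int_{\{v>\ell\}}v^{p+1}\leq2^{p+1}\nm{v-\sigma_\xi}^{p+1}=o(1)$. So Lemma~\ref{lem:bounds}\,(2) gives an upper bound on $[\tau_1-1,\tau_2]$.
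\end{proof}

For $F(v)\in\cN$, we call the parameter of $F(v)$ simply the parameter of $v$.

\begin{lem}[Degree]\label{lem:degree}
Let $v$ be an ancient solution for which $\int v^{p+1}$ stays bounded as $\tau\to-\infty$. Then there is an integer $k\geq1$ such that $\int v^{p+1}\to k$, $I(v)\nearrow\frac km$ and $\nm{\dot Z}\to0$ as $\tau\to-\infty$. For this $k$ and every $\eta>0$, we have $v(\tau)\in\cV_\eta$ for all sufficiently negative $\tau$.
\end{lem}

\begin{proof}
The energy $I$ is monotone and bounded from above, so it converges as $\tau\to-\infty$. By \eqref{eqn:speed}, $\nm{v-Z}=\nm{\dot Z}\to0$. Since $\nm Z\leq\nm v_{p+1}^p$, Struwe's theorem applies along every sequence of times tending to $-\infty$. The number $k$ of bubbles is determined by $\lim I$.

If $k=0$, then $\nm v\to0$. For very negative times we would then have
\[\tfrac p{p+1}\tfrac d{d\tau}\int v^{p+1}=\int v^{p+1}-\nm v^2<0,\]
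which contradicts $\int v^{p+1}\to0$.
\end{proof}

\section{Uniqueness}

\begin{lem}[Cone condition]\label{lem:cone}
There exists $\delta_0>0$ such that the following holds for all sufficiently small $\eta$. Let $v_1,v_2$ be solutions which stay in $\cV_\eta$ on $]-\infty,0]$. Let $\zeta=F(v_1)-F(v_2)$ and let $P$ be the projection belonging to the parameter $\xi$ of $v_1$. If
\[\nm{\zeta(0)}<\delta_0\qquad\text{and}\qquad\nm{\zeta(0)}^2\geq2\nm{P\zeta(0)}^2,\]
then $v_1=v_2$.
\end{lem}

\begin{proof}
Let $f=v_1-v_2$ and $A=p\int_0^1(v_2+sf)^{p-1}ds$. Then
\[\dot\zeta=\zeta-f,\qquad L\zeta=Af,\qquad D\vcentcolon=\sk{f,\zeta}=\int Af^2 .\]
We write $\zeta^-=\zeta-P\zeta$ and study
\[G=\nm\zeta^2-2\nm{P\zeta}^2=\nm{\zeta^-}^2-\nm{P\zeta}^2.\]
In the first three steps we consider times at which $\nm\zeta\leq\delta_0$, and $o(1)$ refers to $\delta_0+\eta\to0$. Since $\nm f\leq\delta_0+2\eta$, statement \eqref{eqn:weight} gives $\nm{A-A_\xi}_{m/2}=o(1)$.

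\emph{Step 1.} By Lemma~\ref{lem:compact}, $A\geq v_1^{p-1}\geq cU_i^{p-1}$. This is where non-negative scalar curvature is used. It implies $\abs{A-pU_i^{p-1}}\leq CA$. By \eqref{eqn:psi} and the Cauchy--Schwarz inequality,
\begin{align*}
\abs[\big]{\sk{f,\psi_{il}}-\mu_l\sk{\zeta,\psi_{il}}}
&=\mu_l\abs[\Big]{\int f\,(pU_i^{p-1}-A)\psi_{il}}
\leq CD^{\frac12}\Bigl(\int\abs{A-pU_i^{p-1}}\,U_i^2\Bigr)^{\frac12}.
\end{align*}
The last integral is at most $\nm{A-A_\xi}_{m/2}+p\sum_{j\neq i}\int U_j^{p-1}U_i^2$, which is $o(1)$ by \eqref{eqn:XY}. Hence
\begin{align}\label{eqn:step1}
\nm{Pf-B\zeta}\leq o(1)\bigl(D^{\frac12}+\nm\zeta\bigr).
\end{align}

\emph{Step 2.} For every $h\in H$, the inequality $\int A(f-h)^2\geq0$ gives
\[D\geq2\sk{\zeta,h}-\sk{Kh,h}-o(1)\nm h^2.\]
We choose $h=B\zeta+\frac{m+4}m\zeta^-$ and apply Lemma~\ref{lem:gap} to obtain
\begin{align}\label{eqn:step2}
D\geq\sk{B\zeta,\zeta}+\tfrac{m+4}m\nm{\zeta^-}^2-o(1)\nm\zeta^2 .
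\end{align}

\emph{Step 3.} We have $\nm{\dot P}\leq C\abs{\dot\xi}=o(1)$. Using \eqref{eqn:step1}, then \eqref{eqn:step2}, and finally $B\leq P+o(1)$, we compute
\begin{align*}
\tfrac12\dot G&=G-D+2\sk{\zeta,Pf}-\sk{\dot P\zeta,\zeta}\\
&\leq G-(1-o(1))D+2\sk{B\zeta,\zeta}+o(1)\nm\zeta^2\\
&\leq G+\sk{B\zeta,\zeta}-\tfrac{m+4}m\nm{\zeta^-}^2+o(1)\nm\zeta^2\\
&\leq-\tfrac4m\nm{\zeta^-}^2+o(1)\nm\zeta^2 .
\end{align*}
Since $2\nm{\zeta^-}^2=G+\nm\zeta^2$, we conclude for small $\delta_0$ and $\eta$ that
\begin{align}\label{eqn:cone}
\tfrac d{d\tau}\bigl(e^{\frac{4\tau}m}G\bigr)\leq-\tfrac2me^{\frac{4\tau}m}\nm\zeta^2 .
\end{align}

\emph{Step 4.} Suppose that $\nm\zeta\leq\delta_0$ on $[\tau_1,0]$. Then $G\geq0$ on this interval, by \eqref{eqn:cone} and $G(0)\geq0$. Write $F(v_1)=\sigma_\xi+w_1$ and $F(v_2)=\sigma_{\xi'}+w_2$. By \eqref{eqn:close} we may assume $\dist(\xi,\xi')\leq C(\nm\zeta+\nm{w_1})$. Since $E_\xi$ is the tangent space at $\sigma_\xi$, Taylor's formula gives
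\begin{align*}
\tfrac1{\sqrt2}\nm\zeta\leq\nm{\zeta^-}&\leq C\dist(\xi,\xi')^2+\nm{w_1}+\nm{w_2}\\
&\leq C\delta_0\nm\zeta+C(\nm{w_1}+\nm{w_2}).
\end{align*}
We first fix $\delta_0$ so small that the first term can be absorbed. For small $\eta$, we then get $\nm\zeta\leq\frac12\delta_0$ on $[\tau_1,0]$. By continuity, $\nm\zeta\leq\delta_0$ holds for all $\tau\leq0$. Integrating \eqref{eqn:cone} yields
\[\tfrac2m\int_{\tau_1}^0e^{\frac{4\tau}m}\nm\zeta^2\,d\tau\leq e^{\frac{4\tau_1}m}G(\tau_1)\leq e^{\frac{4\tau_1}m}\delta_0^2 .\]
Letting $\tau_1\to-\infty$, we obtain $\zeta=0$.
\end{proof}

We may apply the lemma to $v$ and $v(\cdot-s)$ at any time $\tau\leq0$, divide by $s^2$ and let $s\searrow0$. This shows that every solution which stays in $\cV_\eta$ on $]-\infty,0]$ satisfies
\begin{align}\label{eqn:velocity}
\nm{\dot Z}^2\leq2\nm{P\dot Z}^2 .
\end{align}

\section{Existence}

\begin{lem}[Local parametrisation]\label{lem:existence}
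For every sufficiently small $\eta>0$ there exists $\varepsilon>0$ with the following property. For each $\xi^*$ with $\Lambda(\xi^*)<\varepsilon$ there is exactly one solution $v$ of degree $k$ on $]-\infty,0]$ such that $F(v(0))$ lies in $\cN$ and has the parameter $\xi^*$. This solution stays in $\cV_{\eta/2}$ and depends continuously on $\xi^*$.
\end{lem}

\begin{proof}
We choose $\varepsilon_1>0$ so small that $V_\xi\in\cV_{\eta/6}$ whenever $\Lambda(\xi)\leq\varepsilon_1$. Then we choose $0<\delta<\min\{\frac12c_0\varepsilon_1,(\frac\eta{2e})^2\}$. By Lemmata \ref{lem:energy} and \ref{lem:attraction}\,(2), there exists $0<\varepsilon<\frac14\varepsilon_1$ such that
\begin{align}\label{eqn:fibre}
I(v)>\tfrac km-\delta\quad\text{whenever $F(v)\in\cN$ has a parameter with $\Lambda<\varepsilon$.}
\end{align}

\emph{Step 1. Uniqueness.} A solution as in the statement satisfies $\frac km-\delta<I\leq\frac km$ on $]-\infty,0]$. By \eqref{eqn:speed}, it stays in $\cV_{\eta/2}$. For two such solutions, $\zeta(0)=w_1-w_2$ is small and orthogonal to $E_{\xi^*}$. By Lemma~\ref{lem:cone} they coincide.

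\emph{Step 2. Finite time intervals.} Fix $S>0$. For $\Lambda(\xi)<\varepsilon_1$, let $v^\xi$ be the solution with $v^\xi(0)=V_\xi$. It satisfies $Lv^\xi\geq0$ because $LV_\xi\geq0$. Let $\mathcal O$ be the set of all $(s,\xi)$ with $0\leq s\leq S$ and $\Lambda(\xi)<\varepsilon_1$ for which $v^\xi$ exists and stays in $\cV_\eta$ on $[0,s]$. This set is relatively open in $[0,S]\times\R^k\times\Hyp^k$.

Let $\Pi(s,\xi)$ be the parameter of $v^\xi(s)$, ordered so that it is continuous in $s$ and close to $\xi$ for $s=0$. Then $\Pi$ is continuous on $\mathcal O$. We claim that $\Pi^{-1}(\xi^*)$ is compact.

Let $\Pi(s,\xi)=\xi^*$. By \eqref{eqn:fibre} and Lemma~\ref{lem:attraction}\,(1),
\[\tfrac km-\delta<I(v^\xi(s))\leq I(V_\xi)\leq\tfrac km-c_0\Lambda(\xi).\]
Hence $\Lambda(\xi)\leq\frac12\varepsilon_1$, and the energy drops by less than $\delta$ on $[0,s]$. Lemma~\ref{lem:energy} gives $\nm{\dot Z}\leq\frac e6\eta$ for $\tau\leq1$ and $\nm{\dot Z}\leq e\sqrt\delta$ for $\tau\geq1$. So $v^\xi$ stays in $\cV_{\eta/2}$ on $[0,s]$. By Lemma~\ref{lem:compact}, its parameter stays within distance $C(1+S)$ of $\xi^*$, and so does $\xi$.

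These solutions therefore have uniformly smooth initial data and uniform positive upper and lower bounds. Any sequence in $\Pi^{-1}(\xi^*)$ thus has a subsequence along which the solutions converge smoothly. The limit point lies in $\mathcal O$, which proves the claim.

By homotopy invariance, the Brouwer degree of $\Pi(s,\cdot)$ at $\xi^*$ does not depend on $s$. For $s=0$, the domain is $\{\Lambda<\varepsilon_1\}$, and $\dist(\Pi(0,\xi),\xi)\leq CQ^{p/(p+1)}$ by Lemma~\ref{lem:attraction} and \eqref{eqn:close}. For small $\varepsilon_1$, it follows that $\Lambda\geq\frac12\Lambda(\xi)$ along the geodesic from $\xi$ to $\Pi(0,\xi)$. So the geodesic homotopy to the identity attains $\xi^*$ only on a bounded subset of $\{\Lambda\leq\frac12\varepsilon_1\}$, and the degree is $1$. In particular, there is $\xi$ with $\Pi(S,\xi)=\xi^*$.

\emph{Step 3. The limit.} After a translation in time, we have for every $S$ a solution in $\cV_{\eta/2}$ on $[-S,0]$ with parameter $\xi^*$ at time $0$. By Lemma~\ref{lem:compact}, a subsequence converges smoothly on compact time intervals as $S\to\infty$. The limit is an ancient solution in $\cV_\eta$ with parameter $\xi^*$ at time $0$. It has degree $k$ by Lemma~\ref{lem:degree}, since we may assume $\eta<\frac1m$. The same compactness together with Step 1 gives the continuous dependence on $\xi^*$.
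\end{proof}

\section{Motion of the bubbles}

In the next two lemmata, $\eta$ is sufficiently small and $v$ is a solution which stays in $\cV_\eta$ on $]-\infty,0]$. We write $Z=\sigma_\xi+w$ and
\[\cE=Q^{1+\frac2m}+\abs b^2.\]

\begin{lem}[Evolution of the parameter]\label{lem:modulation}
We have $\nm{v-V_\xi}^2\leq C\cE$ and
\[\dot b=\tfrac4{m+2}\,b+O(Q+\abs b^2),\qquad c_m\dot a=\nabla Q+O(\cE).\]
\end{lem}

\begin{proof}
Let $V=V_\xi$ and $h=v-V=w+(\sigma_\xi-V)-\dot Z$. By Lemma~\ref{lem:attraction}\,(1) and \eqref{eqn:weight},
\[\nm{w-Kh}=\nm{F(v)-\sigma_\xi-Kh}\leq o(1)\nm h+CQ^{\frac p{p+1}}.\]
We pair $w-Kh$ with $w$ and use Lemma~\ref{lem:gap} and $\nm{\sigma_\xi-V}\leq C\abs b$. Since $\frac{2p}{p+1}=1+\frac2m$, this gives
\begin{align}\label{eqn:wh}
\nm w^2+\nm h^2\leq C(\cE+\nm{\dot Z}^2).
\end{align}

Fix $i$ and consider
\begin{align*}
\mathcal R&=v^p-\sum_ju_j^p-pu_i^{p-1}(v-u_i)\\
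&=\bigl(v^p-V^p-pV^{p-1}h\bigr)+\Bigl(V^p-\sum_ju_j^p-pu_i^{p-1}\sum_{j\neq i}u_j\Bigr)+p\bigl(V^{p-1}-u_i^{p-1}\bigr)h .
\end{align*}
Distinguishing the cases $u_i=X$ and $u_i\leq Y$ for the second and third term, we find
\[\abs{\mathcal R}\,u_i\leq C\bigl(V^{p-1}h^2+\abs h^{p+1}\bigr)+C\bigl(X^{p-1}Y^2+XY^p\bigr)+CX^{p-1}Y\abs h .\]
Since $1+\frac2m\leq\min\{2,p\}$, estimate \eqref{eqn:XY} yields $\int\abs{\mathcal R}U_i\leq C(\nm h^2+Q^{1+2/m})$.

On the other hand, $v^p-\sum u_j^p=Lw$ and $w\perp\psi_{il}$. By \eqref{eqn:psi},
\[\int\mathcal R\psi_{il}=-\mu_l^{-1}(1+b_i)^{1-\frac1p}\sk{v-u_i,\psi_{il}}.\]
Therefore $\sk{v-u_i,\psi_{il}}=O(\cE+\nm{\dot Z}^2)$. Inserting this in $\dot Z=\sigma_\xi+w-v$, we obtain
\begin{align}\label{eqn:projected}
\sk{\dot Z,\psi_{il}}=\bigl(1+b_i-(1+b_i)^{\frac1p}\bigr)\sk{U_i,\psi_{il}}+\sum_{j\neq i}(1+b_j)\sk{U_j,\psi_{il}}+O(\cE+\nm{\dot Z}^2).
\end{align}
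Combined with \eqref{eqn:velocity} and $\nm{\dot Z}<\eta$, this gives $\nm{\dot Z}\leq C(Q+\abs b)$. Hence $\nm{\dot Z}^2\leq C\cE$, and the first claim follows from \eqref{eqn:wh}.

Differentiating $\sk{w,\psi_{il}}=0$ shows that $\sk{\dot Z,\psi_{il}}=\sk{\dot\sigma_\xi,\psi_{il}}+O(\nm w\abs{\dot\xi})$. Up to an error $O(Q\abs{\dot\xi})$, the term $\sk{\dot\sigma_\xi,\psi_{il}}$ equals $\dot b_i$ for $l=0$. For $l\geq1$, it equals $(1+b_i)c_m$ times the $l$-th component of $\dot a_i$. Since $\abs{\dot\xi}\leq C(Q+\abs b)$, all these errors are $O(\cE)$. Finally, for $l\geq1$, we have $\sk{U_i,\psi_{il}}=0$, and $\sk{U_j,\psi_{il}}$ is the $l$-th component of $\nabla_{a_i}q_{ij}$. The two equations now follow from \eqref{eqn:projected}.
\end{proof}

\begin{lem}[Monotonicity]\label{lem:monotone}
We have $\dot\Lambda\geq c\Lambda^2$ and $\frac d{d\tau}\abs b^2\geq c\abs b^2-CQ^2$.
\end{lem}

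\begin{proof}
We first show that $\abs{\nabla Q}\geq cQ$. Let $r_i=\dist(a_1,a_i)$ and let $\varphi(r)$ be the measure of $[0,r]\cap\bigcup_l[r_l-1,r_l+1]$. Then $\varphi\leq2k$, and $\varphi(r_j)-\varphi(r_i)\geq\min\{1,r_j-r_i\}$ for $r_i\leq r_j$. We move each point $a_i$ away from $a_1$ with speed $\varphi(r_i)$.

The distances to $a_1$ grow at rate at least $1$. For any other pair with $r_i\leq r_j$, the distance $d=\dist(a_i,a_j)$ grows at the rate
\[\varphi(r_i)\cos\theta_i+\varphi(r_j)\cos\theta_j=\varphi(r_i)(\cos\theta_i+\cos\theta_j)+\bigl(\varphi(r_j)-\varphi(r_i)\bigr)\cos\theta_j .\]
Here $\theta_i$ and $\theta_j$ are the angles of the triangle $a_1a_ia_j$ at $a_i$ and $a_j$, so that $\theta_i+\theta_j\leq\pi$ and
\begin{align}\label{eqn:cosine}
\cos\theta_i=\frac{\cosh r_i\cosh d-\cosh r_j}{\sinh r_i\sinh d},
\end{align}
and likewise for $\theta_j$. Since $d$ is large, $\cos\theta_j\geq\tanh\frac d2\geq\frac12$. If $r_j\leq r_i+1$, then $\cos\theta_i\geq0$, and the first expression for the rate is at least $\frac12$. Otherwise the second one is. By \eqref{eqn:q}, $Q$ decreases at rate at least $cQ$ along this bounded vector, which proves $\abs{\nabla Q}\geq cQ$.

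Lemma~\ref{lem:modulation} and $\abs{\nabla Q}\leq CQ$ now give the claim for $\abs b^2$, as well as
\[\dot Q\geq cQ^2-CQ\abs b^2,\qquad\tfrac d{d\tau}\abs b^3\geq c\abs b^3-CQ\abs b^2 .\]
Since $Q\abs b^2\leq\abs b^{1/2}(Q^2+\abs b^3)$, we obtain $\dot\Lambda\geq c(Q^2+\abs b^3)\geq c\Lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma~\ref{lem:removable} applies on every compact time interval, after a translation in $t$ if necessary. Together with Lemma~\ref{lem:degree} it proves (1).

For (2), we fix $\eta$ so small that all the lemmata apply with $2\eta$, and take $\varepsilon$ from Lemma~\ref{lem:existence}. If $k=1$, the shrinking round spheres attain every parameter with $\Lambda<\varepsilon$. By Lemmata \ref{lem:degree} and \ref{lem:existence} there are no other flows of degree one. We assign to each of them its point in $\Hyp$, labelled by its extinction time.

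Let $k\geq2$ and let $\Sigma$ be the set $\{\Lambda=\frac\varepsilon2\}$ modulo permutations. For $(\xi,s)\in\Sigma\times\R$, Lemma~\ref{lem:existence} provides a unique flow of degree $k$ with parameter $\xi$ at time $\tau=s$. This defines a continuous map $\Sigma\times\R\to\mathcal M_k$. It is injective, because $\Lambda$ is strictly increasing on $]-\infty,s]$ by Lemma~\ref{lem:monotone}.

To see that it is surjective, let $v$ be any solution of degree $k$. Let $s$ be the supremum of the times up to which $v$ exists with $Z\in\cN$ and $\Lambda<\frac\varepsilon2$. By Lemmata \ref{lem:degree} and \ref{lem:compact}, $s>-\infty$. Before time $s$, the solution stays in $\cV_{\eta/2}$. Since $\Lambda>0$ and $\dot\Lambda\geq c\Lambda^2$, the time $s$ is finite. By Lemma~\ref{lem:compact}, the solution continues beyond $s$ and $Z(s)\in\cN$. Hence $\Lambda=\frac\varepsilon2$ at time $s$. As $\dot\Lambda>0$ at that time, $s$ and $\xi(s)$ depend continuously on the flow. Thus $\mathcal M_k$ is homeomorphic to $\Sigma\times\R$.

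It remains to identify $\mathcal C_k$ with $\Sigma\times\R$. Given $(b,a)\in\mathcal C_k$, let $o\in\Hyp$ be the barycentre of the points, characterised by $\sum_i\exp_o^{-1}a_i=0$. For $s\in\R$ we replace $b_i$ by $e^{-s}b_i$ and $a_i$ by $\exp_o(e^s\exp_o^{-1}a_i)$. This preserves the barycentre and hence defines a continuous action of $\R$ on $\mathcal C_k$.

Along an orbit, each mutual distance is a convex function of $e^s$ which vanishes at $e^s=0$. So it increases strictly from $0$ to $\infty$. Therefore $\Lambda>\varepsilon$ for very negative $s$, and $\Lambda\to0$ as $s\to\infty$. By \eqref{eqn:q}, $\Lambda$ is strictly decreasing wherever $\Lambda<\varepsilon$. Every orbit thus crosses $\Sigma$ exactly once, and $\mathcal C_k$ is homeomorphic to $\Sigma\times\R$. Both homeomorphisms commute with the M\"obius group, acting trivially on the factor $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:motion}]
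After a translation in $\tau$, the solution stays in $\cV_\eta$ on $]-\infty,0]$. Integrating the inequalities of Lemma~\ref{lem:monotone} backwards in time, we obtain
\begin{align}\label{eqn:rates}
Q\leq\Lambda\leq\bigl(\Lambda(0)^{-1}+c\abs\tau\bigr)^{-1},\qquad\int_{-\infty}^0\cE\,d\tau\leq C\Lambda(0)^{\frac2m}+C\abs{b(0)}^2,
\end{align}
and $\abs b=O(\abs\tau^{-1})$. Hence $\cE=O(\abs\tau^{-1-2/m})$, and Lemma~\ref{lem:modulation} gives (1) and (3).

The same lemma gives $\dot Q\leq CQ^2+CQ\abs b^2$. Gronwall's inequality for $1/Q$ then yields $1/Q=O(\abs\tau)$. So $Q$ is comparable to $\abs\tau^{-1}$, and (2) follows from \eqref{eqn:q}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) A symmetry of a flow is a common isometry of the metrics $g(t)$ and hence a M\"obius transformation. By Theorem~\ref{thm:main}, the symmetry group is the stabiliser of the corresponding labelled set. It contains the rotations about a geodesic of $\Hyp$ if and only if all points lie on that geodesic. It is trivial if the labels are distinct and the points do not lie in a totally geodesic hyperplane.

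(2) We use polar coordinates $a_i=(r_i,y_i)$ around the origin of $\Hyp$. Fix a small $\rho>0$ such that the points $x_i$ are more than $6\rho$ apart. In this proof, constants may also depend on $\rho$. For large $r$ and $y\in\prod_i\overline{B_\rho(x_i)}$, let $v$ be the solution of Lemma~\ref{lem:existence} with $b(0)=0$ and $a_i(0)=(r,y_i)$. By \eqref{eqn:rates}, $\int_{-\infty}^0\cE\,d\tau\to0$ as $r\to\infty$.

We follow $v$ backwards in time as long as $r_i\geq r-1$ and $y_i\in B_{2\rho}(x_i)$ for all $i$. Then $\dist(a_i,a_j)=r_i+r_j+O(1)$. By \eqref{eqn:cosine}, the triangle formed by $a_i$, $a_j$ and the origin satisfies $\cos\theta_i\geq\frac12$. So Lemma~\ref{lem:modulation} gives
\begin{align}\label{eqn:radial}
-\dot r_i\geq c\sum_{j\neq i}q_{ij}-C\cE,\qquad\abs{\dot y_i}\leq\frac{\abs{\dot a_i}}{\sinh r_i}\leq Ce^{-r_i}(-\dot r_i+C\cE).
\end{align}
Hence $r_i(\tau')\geq r_i(\tau)-\frac12$ and $\int_{\tau'}^\tau\abs{\dot y_i}\leq Ce^{-r_i(\tau)}$ for $\tau'\leq\tau$. For large $r$, the two conditions therefore persist for all $\tau\leq0$, and $y_i$ has a limit as $\tau\to-\infty$.

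If some $r_i$ stayed bounded, then $\sum_{j\neq i}q_{ij}$ would be comparable to $Q$ and thus to $\abs\tau^{-1}$. This contradicts \eqref{eqn:radial}. Hence $r_i\to\infty$ for every $i$. The bound $Ce^{-r_i(\tau)}$ now shows that the map $y\mapsto y(-\infty)$ is continuous and moves each component by less than $\rho$. By Brouwer's theorem it attains $(x_1,\dots,x_k)$. For this solution we have $U_{a_i}^{p+1}\rightharpoonup\delta_{x_i}$, and the claim follows from Theorem~\ref{thm:motion}\,(1).
\end{proof}

\end{document}
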